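# A higher Bott element at every height, and the algebraic K-theory of Morava E-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Ausoni's computation of $V(1)_*K(ku_p)$ to the tamely ramified extensions $BP\langle n\rangle(\sqrt[e]{\pm v_n})$, for every height $n$ and every $e\mid p^n-1$. We compute their syntomic cohomology modulo $(p,v_1,\dots,v_n)$ at all primes. When $p-1\mid e$, we construct a Bott element with $b^{p-1}=(-1)^nv_{n+1}$. We prove that the motivic spectral sequence degenerates for $p\ge n+3$. At large primes, this computes the $K(n+1)$-local algebraic K-theory of height $n$ Lubin–Tate spectra with Smith–Toda coefficients.

## 1. Introduction

### 1.1. Previous results

For $p\ge5$, Ausoni [Au, Theorem 1.1] constructed $b\in V(1)_{2p+2}K(ku_p)$ with $b^{p-1}=-v_2$. He proved that $V(1)_*K(ku_p)$ has $b$-torsion $\Sigma^{2p-3}\mathbb F_p$, with quotient free of rank $8+4(p-1)$ over $\mathbb F_p[b]$. He regards $ku_p$ as the tamely ramified extension $\ell_p(\sqrt[p-1]{v_1})$.

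The best later results known to us are the following.

- **Height one.** Schrimpel [Sc] computed the mod $(p,v_1)$ syntomic cohomology of $ku$, in the sense of Hahn–Raksit–Wilson [HRW], at all odd primes. This extends Ausoni's computation to $p=3$.
- **Higher heights, unramified.** The groups $V(2)_*K(BP\langle2\rangle_p)$ were computed in [A+]. Angelini-Knoll [AK] computed the mod $(p,\dots,v_n)$ syntomic cohomology of $BP\langle n\rangle$ for all $n$, and its K-theory for $n\le3$. He leaves open the degeneration of the motivic spectral sequence for $n>3$.
- **Higher heights, ramified.** There are structural results, notably splitting and redshift for root adjunctions [ABM] and cyclotomic redshift [BCSY].

We know of no earlier computation for a ramified extension of $BP\langle n\rangle$, or for a Lubin–Tate spectrum, when $n\ge2$.

### 1.2. New results

All spectra are $p$-completed. Fix $n\ge1$ and put
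$$N=p^n-1,\qquad g=\frac N{p-1},\qquad c=(-1)^{n-1},\qquad I=(p,v_1,\dots,v_n),\qquad v=v_{n+1}.$$
Let $P=MU[u]$, with $|u|=2$, be the non-negative part of the periodic Thom spectrum $MUP$. Put $y=u^N$.

Let $B$ be an $\mathbb E_3$-$MU[y]$-algebra form of $BP\langle n\rangle$ in which
$$y\equiv c\,v_n \pmod{p,\dots,v_{n-1}}.$$
Hahn and Wilson construct such a form up to the constant $c$ [HW, §2.1]. The constant can be adjusted because $\mu_{p-1}$ acts on every graded $\mathbb E_\infty$-$\mathbb S_p$-algebra by rescaling.

For $e\mid N$ and a perfect field $k$ of characteristic $p$, define the $\mathbb E_3$-ring
$$R_{e,k}=B\otimes_{MU[y]}MU[u^{N/e}]\otimes\mathbb S_{W(k)} .$$
For $n=1$ this family includes $ku_p$ (Remark 8.1). For $e=N$, the localization $L_{K(n)}R_{N,k}$ is, as an $\mathbb E_1$-ring, the Lubin–Tate spectrum of the height $n$ formal group over $k$ determined by $B$. This follows from the Hopkins–Miller theorem; compare [ABM] and [BHLS]. For algebraically closed $k$ there is only one such spectrum.

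Write $H^{s,w}(R_{e,k})=\pi_{2w-s}(\mathrm{gr}^w TC(R_{e,k})/I)$ for mod $I$ syntomic cohomology, as defined in §2.

**Theorem A.** *Let $p$ be any prime.*

1. *$H^{*,*}(R_{e,k})$ is a free $\mathbb F_p[v]$-module, concentrated in degrees $0\le s\le n+2$. Its generators are listed in Theorem 6.1.*
2. *If $p-1\mid e$, there is a class $b\in H^{0,\,1+p+\dots+p^n}(R_{e,k})$ with*
$$b^{p-1}=(-1)^nv_{n+1}.$$
3. *If moreover $|k|=p^f$, then $H^{s,*}(R_{e,k})$ is free over $\mathbb F_p[b]$ of rank*
$$\binom{n+2}{s}+(n+1)\,ef\binom n{s-1}.$$

A *Smith–Toda spectrum* will mean a spectrum $V$ with a unit $\mathbb S\to V$, of one of two kinds:

- *finite*, with $MU_*V=MU_*/I$;
- *local*, meaning $E(n+1)$-local with $MU_*V=v^{-1}MU_*/I$.

Call $V$ a *ring* if it is homotopy commutative and associative. Finite $V$ exist classically for $n\le3$ and $p>2n$. The complexes $V(1)$ and $V(2)$ are rings for $p\ge5$ and $p\ge7$ respectively. Local rings $V$ exist for every $n$ and all sufficiently large $p$ [SY], [Bar].

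**Theorem B.** *Let $p\ge n+3$ and let $V$ be a Smith–Toda spectrum. Then $V_*TC(R_{e,k})$ has a finite filtration with associated graded $H^{*,*}(R_{e,k})$ if $V$ is finite, and $v^{-1}H^{*,*}(R_{e,k})$ if $V$ is local.*

*Suppose also that $V$ is a ring, $p-1\mid e$ and $|k|=p^f$. Let $v_{n+1}\in V_*K(B)$ be any class detected by $v$. Then there is $b\in V_{2(1+p+\dots+p^n)}K(R_{e,k})$ with $b^{p-1}=(-1)^nv_{n+1}$. Put*
$$\rho=2^{n+2}+2^n(n+1)\,ef .$$

1. *If $V$ is finite, there is an exact sequence of $\mathbb F_p[b]$-modules*
$$0\to\Sigma^{-2}\,\overline\Lambda(\epsilon_1,\dots,\epsilon_n)\to V_*K(R_{e,k})\to L\to0$$
*with $L$ free of rank $\rho$. Here $\overline\Lambda$ is the augmentation ideal of an exterior algebra, and $|\epsilon_l|=2p^l-1$.*
2. *If $V$ is local, then $V_*K(R_{e,k})\cong V_*K(L_{K(n)}R_{e,k})$ is free of rank $\rho$ over $\mathbb F_p[b^{\pm1}]$.*

The case $n=1$, $e=p-1$, $f=1$ gives Ausoni's relation and exact sequence. The case $e=p^n-1$ treats Morava E-theory. For example, for $p\ge7$ the height two theory above over $\mathbb F_{p^2}$ has rank $16+24(p^2-1)$. The case $e=1$ settles the degeneration left open in [AK], for these forms of $BP\langle n\rangle$ and $p\ge n+3$.

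### 1.3. Inputs

We use the Nikolaus–Scholze description of $TC$, and the following results on an $\mathbb E_3$-$MU$-algebra form $C$ of $BP\langle m\rangle$.

**(HW1)** [HW, Theorem E] $THH_*(C/MU)$ is polynomial over $C_*$ on even classes, one of which is $\sigma^2v_{m+1}$.

**(HW2)** [HW, Proposition 6.1.6] The descent spectral sequence for $THH(C;\mathbb F_p)\to THH(C/MU;\mathbb F_p)$ collapses at
$$E_2=\mathbb F_p[\sigma^2v_{m+1}]\otimes\Lambda(\sigma t_1,\dots,\sigma t_{m+1}).$$

The double suspension $\sigma^2x$ is the reduction modulo $t$ of $x/t$, where $t$ is the orientation class in homotopy $S^1$-fixed points [HW, Appendix A].

The descent method comes from [HW] and [HRW], and the weight grading from [ABM]. The duality argument in Proposition 5.1 is Ausoni's. For $n=1$, the Bott relation was detected up to a unit in a cobar complex in [Sc].

The symbol $\doteq$ means equality up to a unit of $\mathbb F_p$.

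## 2. The complexes

Until §6 we take $R=R_{N,\mathbb F_p}$.

**Weights.** Put $A=THH(P)$ and write $MU_*MU=MU_*[\xi_1,\xi_2,\dots]$. Since $\pi_*(P\otimes P)$ is polynomial over $P_*$,
$$A_*=P_*\otimes\Lambda(\sigma u,\sigma\xi_1,\sigma\xi_2,\dots).$$
The grading of $P$ by powers of $u$ gives a $\mathbb Z/N$-grading, called *weight*, on
$$THH(R)=THH(B)\otimes_{THH(MU[y])}A.$$
The map $\mathrm{can}$ preserves weights, and the Frobenius $\varphi$ multiplies them by $p$ [ABM].

Because $\sigma(u^m)=mu^{m-1}\sigma u$, the spectrum $THH(R_{e,\mathbb F_p})$ is the sum of the summands of weight divisible by $N/e$. We give it the corresponding summand of each construction below. Passing to $k$ tensors with $\mathbb S_{W(k)}$ and makes $\varphi$ Frobenius-semilinear.

**Descent.** Put $P^q=P^{\otimes_A(q+1)}$ and $T^q=THH(R)\otimes_AP^q$. The latter is an $\mathbb E_2$-ring with circle action. The Tor spectral sequence gives the following fact.

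> $(*)$ For every even $\mathbb E_\infty$-$A$-algebra $C$, the ring $\pi_*(C\otimes_AP)$ is free over $C_*$, with associated graded a divided power algebra on even classes.

Let $B'=B\otimes_{MU[y]}MU$, a form of $BP\langle n-1\rangle$. We have
$$T^0=THH(B/MU[y])\otimes_{MU[y]}P,\qquad THH(B/MU[y])/y=THH(B'/MU).$$
By (HW1) and $(*)$, each $\pi_*T^q$ is even and free over $R_*$. Define cosimplicial commutative rings
$$\mathcal T=\pi_*T^\bullet/I,\qquad \mathcal N=\pi_*(T^\bullet)^{hS^1}/I,\qquad \mathcal P=\pi_*(T^\bullet)^{tS^1}/I .$$
A subscript $i$ denotes the weight $i$ summand. We write $H^{s,w}$ for cohomology in degree $s$ and internal degree $2w$, and call $2w-s$ the *stem*.

Let $\mathcal T'$ be the complex of (HW2) for $B'$. Then
$$\mathcal T^q=\mathcal T'^{\,0}\otimes_{\mathbb F_p}\Gamma^q,\qquad\text{where }\ \Gamma^q=\mathbb F_p\otimes_{MU_*[y]}\pi_*P^q. \tag{1}$$

Let $t$ be the $p$-typical orientation class. The ring $\mathcal N^q$ is $t$-complete and $t$-torsion-free, with $\mathcal N^q/t=\mathcal T^q$ and $\mathcal N^q[t^{-1}]=\mathcal P^q$. Put $F^m\mathcal P=t^m\mathcal N$.

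Adjust $v_n$ modulo $(p,\dots,v_{n-1})$, and $v$ modulo $I$, so that they map to $cy$ and $0$ in $B_*$. Define $\kappa,\mu\in\pi_*(T^0)^{hS^1}$ by $t\kappa=v_n-cy$ and $t\mu=v$. In $\mathcal N^0$ we then have
$$u^N=-c\,t\kappa,\qquad v=t\mu . \tag{2}$$
In $\mathcal T'^{\,0}$ the class $\kappa$ is $\sigma^2v_n$. By (HW1) and (1), it is a non-zero-divisor in each $\mathcal T^q$.

The second coface map $\eta_R:\mathcal N^0\to\mathcal N^1$ satisfies
$$\eta_R(u)=u+tz,\qquad \eta_R(t)=t\bigl(1+t^p\ell+O(t^{p+1})\bigr). \tag{3}$$
Modulo $t$, the class $z$ represents $\sigma u$, and $\ell\doteq\sigma^2t_1$. The second formula is the usual $p$-typical change of coordinate, together with the fact that each $t_j$ is divisible by $t$.

**The motivic filtration.** The fibre of $A\to P$ is $3$-connective. Hence $THH(R)=\operatorname{Tot}T^\bullet$, and the same holds after applying $(-)^{hS^1}$, $(-)^{tS^1}$ or $(-)^{tC_p}$. In each case we filter the totalization by $\operatorname{Tot}\tau_{\ge2w}$.

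To filter $\varphi$, put
$$D^{q,r}=(T^q)^{tC_p}\otimes_AP^r,$$
where $A$ acts through $\varphi:A\to(P^q)^{tC_p}$. The Frobenius induces equivariant ring maps $T^r\to D^{q,r}$. By $(*)$ and faithfully flat descent, $(T^q)^{tC_p}\to D^{q,\bullet}$ is a resolution on homotopy groups. It remains one after taking homotopy $S^1$-fixed points. Thus $D^{\bullet,\bullet}$ computes the filtrations on the targets of $\varphi$, and $\varphi$ is a map of filtered rings.

This defines the filtration on $TC(R)$. Its associated graded modulo $I$ is
$$\mathcal S=\operatorname{fib}(\varphi-\mathrm{can}:\mathcal N\to\mathcal P).$$

## 3. Formulas for the Frobenius

**Lemma 3.1.** *We have $\mu=\kappa^p$ in $\mathcal T^0$. The $p$-series $[p](t)$ is a unit multiple of $v$ in $\mathcal P^0$.*

*Proof.* Recall that $\pi_*(T^0)^{tC_p}=\pi_*(T^0)^{tS^1}/[p](t)$. The Frobenius gives a ring map $R\to(T^0)^{tC_p}$, which on $P$ is induced by the Tate-valued Frobenius. It sends the Thom class $u$ to $u^p$ times the Euler class of the reduced regular representation of $C_p$. Modulo $p$, the image of $u$ therefore lifts to
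$$\tilde u=-u^pt^{p-1}(1+O(t))\in\pi_*(T^0)^{tS^1}/p .$$

The class $v_j$ is independent of the orientation modulo $(p,\dots,v_{j-1})$. The relations $v_n=cy$ and $v=0$ in $R_*$ thus have two consequences. First, $[p](t)$ divides $v$ modulo $I$. Second, for some $\tilde\kappa$,
$$v_n-c\tilde u^N=[p](t)\,\tilde\kappa\pmod{p,\dots,v_{n-1}} . \tag{4}$$

In (4) the left side is $cy+O(t)$, while $[p](t)=t^{p^n}(cy+O(t))$. The class $y$ is a non-zero-divisor on $\pi_*T^0/(p,\dots,v_{n-1})$. Hence
$$\tilde\kappa=t^{-p^n}(1+O(t)).$$
Now reduce (4) modulo $v_n$ and use (2). This gives
$$[p](t)=t^{p^{n+1}+1}\kappa^p(1+O(t)).$$

On the other hand, the $p$-series modulo $I$ starts with $vt^{p^{n+1}}$, and all its coefficients vanish in $\mathcal T^0$. So $[p](t)=t^{p^{n+1}+1}(\mu+O(t))$. Hence $\mu=\kappa^p$ in $\mathcal T^0$. This class is a non-zero-divisor, so $v/[p](t)=t^{-p^{n+1}}(1+O(t))$ is a unit. ∎

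It follows that $p,v_1,\dots,v_n,[p](t)$ is a regular sequence on $\pi_*(T^q)^{tS^1}$. So no higher Tor appears when the homotopy of $(T^q)^{tC_p}$, $D^{q,r}$ or $(D^{q,r})^{hS^1}$ is reduced modulo $I$. Moreover
$$\bar{\mathcal P}:=\mathcal P/v=\pi_*(T^\bullet)^{tC_p}/I .$$
Consequently $\varphi:\mathcal N/v\to\bar{\mathcal P}$ factors through $\varphi:\mathcal T\to\bar{\mathcal P}$.

**Lemma 3.2.** *The class $\varphi(\mu)$ is a unit. For odd $p$, we have $\varphi(u^g\kappa)=u^g\kappa\,(1+O(t))$ in $\bar{\mathcal P}^0$.*

*Proof.* Work in $\pi_*(D^{0,0})^{hS^1}/I$. Both $\varphi(t)$ and $[p](t)$ are orientation classes for the circle $S^1/C_p$. Their ratio is therefore $1$ modulo $[p](t)$. Since $\varphi(t)\varphi(\mu)=v$, Lemma 3.1 gives the first claim.

We have $\varphi(u)\equiv\tilde u$ modulo $[p](t)$, and $\varphi(t)\varphi(\kappa)=-c\varphi(u)^N$. Comparison with (4) gives $\varphi(\kappa)\equiv\tilde\kappa$ modulo $([p](t),\tilde u^{N-1})$. Since $[p](t)$ divides $\tilde u^N$, we obtain modulo $[p](t)$
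$$\varphi(u^g\kappa)=\tilde u^g\tilde\kappa=(-1)^gu^{g+N}t^{-1}(1+O(t))=(-1)^{g+1}c\,u^g\kappa\,(1+O(t)).$$
Finally $g\equiv n\pmod 2$, so the sign is $+1$. ∎

This last step is the reason for choosing $c=(-1)^{n-1}$.

## 4. Hochschild homology

For $1\le l\le n+1$ put $\lambda_l=[\ell^{p^{l-1}}]\in H^{1,p^l}(\mathcal T_0)$. We also use the formal symbol $\lambda_0=\sigma u/u$, of bidegree $(1,1)$. Write $\lambda_S=\prod_{l\in S}\lambda_l$.

**Proposition 4.1.**

1. *$H(\mathcal T_0)=\Lambda(\lambda_1,\dots,\lambda_{n+1})\otimes\mathbb F_p[\mu]$, and $\lambda_{n+1}\doteq u^{N-1}\kappa^{p-1}\sigma u$.*
2. *For $0<i<N$, a basis of $H(\mathcal T_i)$ is given by the monomials $\lambda_Su^i\kappa^j$, with $S\subset\{0,\dots,n\}$ and $j\ge0$. They have pairwise distinct bidegrees.*
3. *Each monomial in part 2 divides $\lambda_1\cdots\lambda_{n+1}\mu^r$ for some $r$.*

*Proof.* The Tor filtration on $\pi_*P^\bullet$ has as associated graded the cobar complex of a divided power Hopf algebra. The cohomology of that complex is exterior on the primitives $z$ and $\sigma^2\xi_j$, which are cocycles in $\pi_*P^\bullet$. The same holds after reduction, so
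$$H(\Gamma)=\mathbb F_p[u]/u^N\otimes\Lambda(\sigma u,\sigma\xi_1,\sigma\xi_2,\dots).$$

The ring $\Gamma$ retains the $\mathbb N$-grading of $P$. Its degree zero part $\Gamma_{(0)}$ is the cobar complex of
$$\mathbb F_p\otimes_{MU_*}\pi_*(MU\otimes_{THH(MU)}MU)=H_*(BSU;\mathbb F_p).$$
This ring is polynomial, so $\ell^{p^{l-1}}$ is a nonzero primitive. Hence $\lambda_l\doteq\sigma t_l$.

Let $G^j\mathcal T$ be the ideal generated by the part of $\Gamma$ of $\mathbb N$-degree at least $j$. By (1), $\mathrm{gr}_G\mathcal T=\mathcal T'\otimes_{\Gamma_{(0)}}\Gamma$. We claim that the cup product is an isomorphism
$$H(\mathcal T')\otimes\mathbb F_p[u]/u^N\otimes\Lambda(\sigma u)\xrightarrow{\ \cong\ }H(\mathrm{gr}_G\mathcal T).$$
Indeed, $\mathcal T'$ is the cobar complex of a bounded-below comodule over $H_*(BSU;\mathbb F_p)$. Filtering this comodule by degree reduces the claim to the trivial comodule, which was just treated. By (HW2),
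$$H(\mathcal T')=\Lambda(\lambda_1,\dots,\lambda_n)\otimes\mathbb F_p[\kappa].$$

In weight $0<i<N$ only $\mathrm{gr}_G^i$ has cohomology, which gives the basis in part 2. The monomial $\lambda_Su^i\kappa^j$ has
$$s=|S|,\qquad w=i+jp^n+\sum_{l\in S}p^l .$$
The residue of $w$ modulo $p^n$ determines $S\setminus\{n\}$. Then $s$ determines $S$, and $w$ determines $j$.

In weight zero only $\mathrm{gr}_G^0$ and $\mathrm{gr}_G^N$ contribute. Formulas (2) and (3) give
$$\theta:=\eta_R(\kappa)-\kappa\equiv-cNu^{N-1}z-c\tbinom N2tu^{N-2}z^2\pmod{t^2}. \tag{5}$$
So the one differential is the derivation with $\kappa\mapsto c\,u^{N-1}\sigma u$ and $\lambda_l\mapsto0$. It leaves
$$\Lambda(\lambda_1,\dots,\lambda_n,\;u^{N-1}\kappa^{p-1}\sigma u)\otimes\mathbb F_p[\kappa^p].$$

Now $H(\mathcal T_0)$ is the $E_2$-term of a descent spectral sequence for $THH_*(B;\mathbb F_p)$. There $\sigma t_{n+1}\ne0$ by (HW2). The only class in its stem is $u^{N-1}\kappa^{p-1}\sigma u$, which has $s=1$. This proves part 1.

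For part 3, let $S'$ be the complement of $S$ in $\{0,\dots,n\}$. Multiply by $\lambda_{S'}u^{N-i}\kappa^{j'}$, where $j+j'\equiv-1\pmod p$, and compute the product in $\mathrm{gr}^N_G$. ∎

**Lemma 4.2.** *The classes $\lambda_1,\dots,\lambda_{n+1}$ lift to $H^1(\mathcal S_0)$.*

*Proof.* The trace $K_{2p-1}(\mathbb Z)\to THH_{2p-1}(\mathbb Z)=\mathbb Z/p$ is onto [Ro]. The map $K(B)\to K(\mathbb Z_p)$ is $(2p-1)$-connected. So some class in $TC_{2p-1}(B)$ maps to $\sigma t_1\in THH_*(B;\mathbb F_p)$.

The spectrum $\mathrm{gr}^wTC$ has no homotopy above degree $2w$, so this class lies in filtration $p$. It gives an element of $H^{1,p}(\mathcal S_0)$ with nonzero image in $H^{1,p}(\mathcal T_0)=\mathbb F_p\lambda_1$.

The levelwise $p$-th power map commutes with every map of cosimplicial or bicosimplicial commutative $\mathbb F_p$-algebras. In particular it commutes with $\mathrm{can}$ and $\varphi$. It sends $\lambda_l$ to $\lambda_{l+1}$, which gives the remaining lifts. ∎

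This is an algebraic version of the power operation construction of Ausoni and Rognes [AR].

## 5. The Tate spectral sequence

The filtration $F$ on $\bar{\mathcal P}$ gives a multiplicative spectral sequence
$$E_1=(H(\mathcal T)/\mu)[t^{\pm1}]\Longrightarrow H(\bar{\mathcal P}),$$
in which $d_r$ raises the exponent of $t$ by $r$. It converges strongly, since the filtration is complete and $E_1$ is finite for each $w$.

For $0<i<N$, let $i_0\in\{0,\dots,p-1\}$ be the residue of $i$ modulo $p$. Let $0<i^\pm<N$ be the residue of $p^{\pm1}i$ modulo $N$, so that $pi^-=i+Ni_0$. Put
$$x_i=u^i\kappa^{i_0},\qquad m_i=i+i_0p^n-i^-=(p-1)i^-+i_0 .$$
Then $0<m_i<(p-1)p^n$. Moreover $p^n\mid m_i$ exactly when $i=i^-$, that is, when $i=ag$ with $0<a<p-1$. In that case $x_i=x_g^a$ and $m_i=ap^n$.

**Proposition 5.1.** *The nonzero differentials are as follows.*

- *In weight $0$, for $1\le l\le n+1$, $l\notin S$ and $\operatorname{ord}_p m=l-1$:*
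$$d_{p^l}(\lambda_St^m)\doteq\lambda_l\lambda_St^{m+p^l}.$$
- *In weight $i\neq0$, for $0\notin S$, $0\le j<p$ and $j\ne i_0$:*
$$d_1(\lambda_Su^i\kappa^jt^m)\doteq\lambda_0\lambda_Su^i\kappa^jt^{m+1}.$$
- *In weight $i\ne0$, for $1\le l\le n$, $l\notin S$ and $\operatorname{ord}_p(m-m_i)=l-1$:*
$$d_{p^l}(\lambda_Sx_it^m)\doteq\lambda_l\lambda_Sx_it^{m+p^l}.$$

*The Frobenius induces an isomorphism $H(\mathcal T)[\mu^{-1}]\cong H(\bar{\mathcal P})$. Up to units, $\varphi(\lambda_S\mu^j)$ is detected by $\lambda_St^{-jp^{n+1}}$, and $\varphi(\lambda_Su^{i^-}\kappa^j)$ is detected by $\lambda_Sx_it^{m_i-jp^n}$.*

*If $x$ is $\lambda_S$ in weight zero, or $\lambda_Sx_{ag}$, then $\varphi(x)$ is detected by $x$ itself, with coefficient $1$.*

*Proof.* **Weight zero.** By Lemma 4.2, each $\lambda_l$ is a permanent cycle representing $\varphi(\lambda_l)$. Raising (3) to the power $p^{l-1}$ gives
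$$d_{p^l}(t^{p^{l-1}})\doteq t^{p^{l-1}+p^l}\lambda_l .$$
This leaves $\Lambda(\lambda_1,\dots,\lambda_{n+1})[t^{\pm p^{n+1}}]$. The unit $\varphi(\mu)$ must be detected by a multiple of $t^{-p^{n+1}}$, so there are no further differentials.

In particular $\varphi(\lambda_1\cdots\lambda_{n+1}\mu^r)\ne0$. By parts 2 and 3 of Proposition 4.1, $\varphi$ is injective on $H(\mathcal T_i)[\mu^{-1}]$ for every $i$.

**The first differential in weight $i\neq0$.** By (2) and (5),
$$u\theta\equiv t\bigl(N\kappa z-c\tbinom N2u^{N-1}z^2\bigr)\pmod{t^2}.$$
Also $\theta$ reduces modulo $t$ to an element of $G^N$. Hence, modulo $t$ and $G^{i+1}$,
$$t^{-1}\bigl((u+tz)^i(\kappa+\theta)^j-u^i\kappa^j\bigr)\equiv(i+jN)\,u^{i-1}\kappa^jz .$$
So $d_1(u^i\kappa^j)=(i-j)\,t\lambda_0u^i\kappa^j$.

The class $\lambda_0x_i$ is a $d_1$-cycle. For odd $p$ there is no possible target. For $p=2$ the only one is $t\lambda_1\lambda_nu^i\kappa^{i_0-1}$, which is not itself a cycle. Therefore, in weight $i$,
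$$E_2=\Lambda(\lambda_1,\dots,\lambda_n)[t^{\pm1}]\{x_i,\lambda_0x_i\}.$$

**Two permanent cycles.** The nonzero class $\varphi(u^{i^-})$ has $s=0$, so it is detected by $x_it^{m_i}$.

The class $\varphi(\lambda_0u^{i^-})$ is detected by $\lambda_lx_it^{m_i+p^l-1}$ for some $0\le l\le n$. Its product with $\lambda_1\cdots\lambda_n$ is nonzero. That product can only be detected by $\lambda_0\cdots\lambda_nx_it^{m_i}$. Multiplication by $\lambda_1\cdots\lambda_n$ cannot lower filtration, so $l=0$.

**The remaining differentials.** Thus $E_2$ is free over $\Lambda(\lambda_1,\dots,\lambda_n)[t^{\pm1}]$ on two permanent cycles. Its module structure over the weight zero spectral sequence determines the differentials through $d_{p^n}$. They leave the classes $\lambda_Sx_it^{m_i-jp^n}$ with $j\in\mathbb Z$. These have the same bidegrees as the basis of $H(\mathcal T_{i^-})[\mu^{-1}]$. Injectivity of $\varphi$ now rules out further differentials and gives the isomorphism.

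**The coefficients.** Lemma 3.2 gives the last assertion for $x_g$. Suppose that $\varphi(\lambda_0x_g)$ is detected by $\gamma\lambda_0x_g$. Since $x_g^{p-2}\cdot\lambda_0x_g\doteq\lambda_{n+1}$, the class $\varphi(\lambda_{n+1})$ is then detected by $\gamma\lambda_{n+1}$. So $\gamma=1$. The other cases are products of these classes. ∎

We call a monomial of $E_1$ a *source*, a *target* or a *survivor*, according to its role in this spectral sequence.

## 6. Syntomic cohomology

We now allow any $e$ and $k$. Put $\mathcal Q=\bar{\mathcal P}/F^1\bar{\mathcal P}$. The kernel of $\mathcal N/v\to\mathcal T$ is killed by $\varphi$, and $\mathrm{can}$ maps it isomorphically onto $F^1\bar{\mathcal P}$. Hence
$$\mathcal S/v\simeq\operatorname{fib}(\varphi-\mathrm{can}:\mathcal T\to\mathcal Q). \tag{6}$$
Let $\partial:H^{s,w}(\mathcal Q)\to H^{s+1,w}(\mathcal S/v)$ be the boundary map. Put $k_{\mathrm{Fr}}=k/\{\alpha^p-\alpha:\alpha\in k\}$.

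In weight $i\ne0$, call an exponent $j\ge0$ *low* if $jp^n<m_{i^+}$, and *high* otherwise. Use the same words for the monomials $\lambda_Su^i\kappa^j$. Low exponents satisfy $j\le p-2$, and high exponents satisfy $j\ge1$. In weight zero, call every monomial high.

**Theorem 6.1.** *As a bigraded group, $H(\mathcal S/v)$ is the sum of the following terms, over the integers $0\le i<N$ divisible by $N/e$.*

*For $i=0$, with $S\subset\{1,\dots,n+1\}$:*

- **(I)** *$(\mathbb F_p\oplus\partial k_{\mathrm{Fr}})\,\lambda_S$.*
- **(II)** *$k\cdot\partial\lambda_St^{-ap^{l-1}}$, for $1\le l\le n+1$, $0<a<p$ and $l\notin S$.*

*For $i\ne0$, with $S\subset\{0,\dots,n\}$:*

- **(I′)** *$(\mathbb F_p\oplus\partial k_{\mathrm{Fr}})\,\lambda_Sx_i$, present only if $g\mid i$.*
- **(III)** *For each $0\le j<p$ with $j\ne i_0$: the terms $k\cdot\lambda_Su^i\kappa^j$ with $0\in S$ if $j$ is low, and the terms $k\cdot\partial\lambda_Su^i\kappa^j$ with $0\notin S$ if $j$ is high.*
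- **(IV)** *For each $1\le l\le n$ and $0\le m<p^l$ with $\operatorname{ord}_p(m+m_i)=l-1$: the terms $k\cdot\partial\lambda_Sx_it^{-m}$ with $l\notin S$. If $m=0$ and $i_0$ is low, these are replaced by the terms $k\cdot\lambda_Sx_i$ with $l\in S$.*

*The bidegrees $(s,w)$ of $u,\kappa,t,\lambda_l,\partial$ are $(0,1)$, $(0,p^n)$, $(0,-1)$, $(1,p^l)$, $(1,0)$ respectively.*

*Proof.* Truncating the spectral sequence of Proposition 5.1 gives $H(\mathcal Q)=Y\oplus C$. Here $Y$ is the image of $H(\bar{\mathcal P})$, with basis the survivors of filtration at most $0$. The complement $C$ has a basis detected by the monomials of filtration $-m\le0$ that support a $d_r$ with $r>m$. For $m=0$ we take these basis elements to be the images under $\mathrm{can}$ of the sources in $H(\mathcal T)$.

The survivors of filtration zero span a direct summand of the two-term complex $H(\mathcal T)\to H(\mathcal Q)$. On this summand $\varphi-\mathrm{can}$ acts on coefficients by $\alpha\mapsto\alpha^p-\alpha$. This gives (I) and (I′).

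Consider the remaining monomials. The map $\varphi$ kills the low ones, and maps the span of the high ones bijectively onto the rest of $Y$. Bijectivity uses that $k$ is perfect. The map $\mathrm{can}$ kills multiples of $\mu$ and targets, and embeds the span of the sources in $C$.

So $\varphi-\mathrm{can}$ is block triangular. Its kernel is spanned by the low targets. Its cokernel is $C$ modulo the low sources of filtration zero. Listing these gives (II), (III) and (IV). ∎

By $t$-adic completeness, the derived limits of $\mathcal N$ and $\mathcal P$ along multiplication by $v$ vanish. The same therefore holds for $\mathcal S$. Since $H(\mathcal S/v)$ vanishes for $w<0$, so does $H(\mathcal S)$. By induction on $w$, $H(\mathcal S)$ lies in stems $\ge-1$.

**Lemma 6.2.** *Put $|v|=2p^{n+1}-2$. A class $\zeta\in H(\mathcal S/v)$ lifts to $H(\mathcal S)$ in each of the following cases.*

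1. *Its stem is less than $|v|$.*
2. *It has stem at most $|v|+2i$ and equals $\partial\omega$, where $\omega\in H(\mathcal Q_i)$ and $0<i<N$.*

*Proof.* The obstruction lies in $H(\mathcal S)$, and its stem is $|v|+1$ less than that of $\zeta$. This settles case 1.

In case 2, let $\beta\zeta\in H(\mathcal S/v)$ be the reduction of the obstruction. It has stem at most $2i-1$, and lies in the summand formed by the nonzero weights.

The image of $\zeta$ in $H(\mathcal N/v)$ is, up to sign, the image of $\omega$ under
$$H(\mathcal Q_i)\to H(F^1\bar{\mathcal P}_i)\to H(\mathcal N_i/v),$$
where the first map is the connecting map. So this image has weight $i$ and is killed by $\mathrm{can}$. By naturality of the Bockstein, the same is true of the image of $\beta\zeta$.

The complex $\mathcal P_i/\mathcal N_i$ is built from the $t^{-m}\mathcal T_i$ with $m\ge1$. Its cohomology, and that of the cone of $v$ on it, therefore lies in stems $\ge2i+2$. Hence $\mathrm{can}$ is injective on $H(\mathcal N_i/v)$ in stems $\le2i$. It follows that $\beta\zeta$ maps to zero in $H(\mathcal N/v)$.

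So $\beta\zeta$ is the boundary of a class in $Y$, of nonzero weights and of stem at most $2i<2p^n$. In nonzero weights, $Y$ is spanned by Frobenius images of high monomials, whose stems exceed $2p^n$. Thus $\beta\zeta=0$.

The obstruction is therefore divisible by $v$. Its stem is less than $|v|-1$, so it vanishes. ∎

**Proof of Theorem A.** Under multiplication by $\lambda_1,\dots,\lambda_{n+1}$, the group $H(\mathcal S/v)$ is generated by those classes of Theorem 6.1 in which $S\setminus\{0\}$ is as small as permitted.

In types (I), (I′), (II) and (III), these generators have stem less than $|v|$. For the exceptional generators of type (IV) we have $i_0\le p-2$, so their stem is at most
$$2i+2(p-2)p^n+2p^n<|v|.$$
The other generators of type (IV) are boundaries, of stem at most
$$2i+2(p-1)p^n+2(p^n-1)=|v|+2i.$$
By Lemmas 4.2 and 6.2, the map $H(\mathcal S)\to H(\mathcal S/v)$ is onto. So $v$ acts injectively on the bounded-below module $H(\mathcal S)$, which is therefore free. This proves part 1.

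For part 2, take $b=v$ if $p=2$. For odd $p$, it suffices to treat $e=p-1$ and $k=\mathbb F_p$. Let $b\in H^0(\mathcal S_g)$ lift $x_g$. Since $\mathcal N^0_g=u^g\mathcal N_0^0$, we have $b=u^g(\kappa+O(t))$. By (2) and Lemma 3.1,
$$b^{p-1}=u^N(\kappa^{p-1}+O(t))\equiv-c\,t\kappa^p\equiv(-1)^nv\pmod{t^2}.$$
As $H^0(\mathcal S_0)=\mathbb F_p[v]$, this congruence is an equality.

For part 3, we count generators in degree $s$. There are $p-1$ weights divisible by $g$, and each contributes dimension $\binom{n+2}s$ in type (I) or (I′). Each of the $e$ weights contributes $(n+1)(p-1)\binom n{s-1}$ copies of $k$ in the other types.

Since $H^{s,*}$ is finitely generated and $b$-torsion-free, it is free over $\mathbb F_p[b]$. Its rank is its $\mathbb F_p[v]$-rank divided by $p-1$. ∎

## 7. Degeneration

Assume from now on that $p\ge n+3$. We show that the preceding computation lifts through $p-1$ steps of the motivic filtration. This section does not require a Smith–Toda spectrum.

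### 7.1. Thickening

Let $\mathbb S^\star=\operatorname{Tot}\tau_{\ge2\star}MU^{\otimes\bullet+1}$ be the even filtration of the sphere [HRW]. It maps naturally to $\tau_{\ge2\star}C$ for every even $\mathbb E_\infty$-ring $C$. So all our filtered spectra and maps are $\mathbb S^\star$-linear.

For a filtered spectrum $X$, write $X/\tau^{p-1}$ for the graded spectrum with terms $X^w/X^{w+p-1}$. By sparseness of the Adams–Novikov $E_2$-term, $\mathrm{gr}^w\mathbb S=0$ unless $p-1\mid w$. Hence $\mathrm{gr}\,\mathbb S$ is the subring of the graded $\mathbb E_\infty$-ring $\mathbb S^\star/\tau^{p-1}$ formed by the terms with $p-1\mid w$. We can therefore define the *thickening*
$$\tilde X=X/\tau^{p-1}\otimes_{\mathrm{gr}\,\mathbb S}\mathrm{gr}\,\mathbb S/I .$$
Here $\mathrm{gr}\,\mathbb S/I$ is the $\mathbb E_\infty$-algebra associated with the comodule algebra $MU_*/I$. Thickening is exact and preserves rings.

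If $\mathcal X$ is the complex computing $\mathrm{gr}X/I$, put $\tilde H^{s,w}(\mathcal X)=\pi_{2w-s}\tilde X^w$. There is a finite Bockstein spectral sequence
$$H(\mathcal X)[\tau]/\tau^{p-1}\Longrightarrow\tilde H(\mathcal X). \tag{7}$$
The class $\tau$ has stem $0$. The differentials send $H^{s,w}$ to $\tau^hH^{s+2h+1,w+h}$ with $h\ge1$.

The objects of §6 also thicken. The filtration $F^m$ is realized by the spectra $(S^{-m\mathbb C}\otimes T^q)^{hS^1}$. Since $H(\mathcal T_0)$ vanishes in stem $|v|$, the class $v$ lifts to the thickening of $F^1\mathcal N_0$. Taking cofibres of multiplication by this lift thickens $F^m\bar{\mathcal P}$ and $\mathcal Q$.

The lift also gives a null-homotopy of $v$ in thickened $THH$ and, via $\varphi$, in thickened $THH^{tC_p}$. The resulting map from thickened $\mathcal P/v$ to thickened $THH^{tC_p}$ is an equivalence, since it is one modulo $\tau$. So $\varphi/v$ again factors through thickened $THH$, and (6) holds for the thickenings.

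### 7.2. A degree lemma

**Lemma 7.1.** *Let $h\ge1$. No two monomials of $H(\mathcal T_i)$ differ in bidegree by $(2h+1,h)$. No two monomials of weight $i$ in $E_r$ differ in bidegree by $(2h+1,h)$ and in filtration by $r$.*

*Proof.* Suppose that there is such a pair, with exterior parts $\lambda_S$ and $\lambda_{S'}$. Put
$$\Delta=\sum_{l\in S'}p^l-\sum_{l\in S}p^l .$$
Every integer has a unique base $p$ expansion with digits in $(-p/2,p/2)$. The digits of $\Delta$ lie in $\{0,\pm1\}$ and sum to $2h+1$. So at least three of them are positive. Also $2h+1\le n+1\le p-2$, which gives $h+1<p/2$.

Let $n'=n$ if $i\ne0$, and $n'=n+1$ if $i=0$. In $H(\mathcal T_i)$, in $E_1$, and in $E_r$ for $r>p^{n'}$, we have $\Delta\equiv h$ or $h+1$ modulo $p^{n'}$. Then only the digits in positions $0$ and $n'$ can be nonzero.

Otherwise $p^{l-1}<r\le p^l$ for some $1\le l\le n'$. By Proposition 5.1, $r=ap^{l-1}$ with $2\le a\le p$, and $\Delta=h+ap^{l-1}$. This number has at most two positive digits. Both cases give a contradiction. ∎

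It follows that (7) collapses for $\mathcal T$ and for $\mathcal T/\mu$. By induction on $r$, the thickened Tate spectral sequence has
$$\tilde E_r\cong E_r[\tau]/\tau^{p-1},\qquad\tilde d_r=d_r\otimes1 .$$
Indeed, after choosing homogeneous lifts of a basis, Lemma 7.1 excludes every term of $\tilde d_r$ involving a positive power of $\tau$.

Consequently, on every page, cycles lift to cycles and boundaries lift to boundaries. In particular, $\tilde H(\mathcal Q)\to H(\mathcal Q)$ is onto.

### 7.3. Lifting the generators

**Proposition 7.2.** *The map $\tilde H(\mathcal S)\to H(\mathcal S)$ is onto.*

*Proof.* We may take $e=N$, since the other cases are summands. We first lift generators to $\tilde H(\mathcal S/v)$. The boundaries $\partial\omega$ lift to boundaries, by the surjectivity just proved.

*Low targets.* Let $x$ be a low target of weight $i$. Choose a lift $\tilde x\in\tilde H(\mathcal T_i)$ whose image in $\tilde E_1$ is a boundary. Then $\mathrm{can}(\tilde x)=0$ in $\tilde H(\mathcal Q)$.

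If $\varphi(\tilde x)$ is nonzero, it is detected by classes $\tau^h\varphi(x')$. Here $x'$ is a monomial of $H(\mathcal T_i)[\mu^{-1}]$ that differs from $x$ in bidegree by $(2h,h)$, with $h\ge0$. In the notation of Lemma 7.1, $\Delta\equiv h\pmod{p^n}$ and the digits of $\Delta$ sum to $2h$. So $\Delta=h+hp^n$, and the exponent of $\kappa$ in $x'$ is $h$ less than in $x$.

All these classes therefore have positive filtration, and $\varphi(\tilde x)=0$ in $\tilde H(\mathcal Q)$. Thus $\tilde x$ and its $k$-multiples lift.

*The classes $\lambda_l$, $x_g$ and $\lambda_0x_g$.* Let such a class have weight $i\in\{0,g\}$ and bidegree $(s,w)$. It suffices to show that $H^{s+2h,w+h}(\mathcal Q_i)=0$ for $h\ge1$. We may assume $2h\le n+1$.

For $\lambda_l$, a monomial $\lambda_St^{-m}$ in this group has $m\equiv h\not\equiv0\pmod p$. It is then a source of $d_p$, so $m<p$ and hence $m=h$. This forces $S=\{l\}$, contradicting $|S|=2h+1$.

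For $\lambda_0^\varepsilon x_g$ with $\varepsilon\in\{0,1\}$, we have $w+h=g+p^n+\varepsilon+h$ and $0<\varepsilon+h<p$. The monomials $\lambda_Sx_gt^{-m}$ with $|S|\ge2$ and $m\ge0$ have second degree greater than $g+p^n+p$. The remaining monomials $\lambda_Su^g\kappa^j$ have $0\notin S$, so their second degree is congruent to $g$ modulo $p$. Neither kind occurs.

*Lifting along $v$.* The proof of Lemma 6.2 uses only exact sequences and bounds on stems. Since $\tau$ has stem $0$ and $\tilde E_\infty=E_\infty[\tau]/\tau^{p-1}$, it applies to $\tilde H$ as well.

It lifts to $\tilde H(\mathcal S)$ the classes $\lambda_1,\dots,\lambda_n$, $x_g$ and $\lambda_0x_g$, together with the boundary and low target generators in the proof of Theorem A. The obstruction for $\lambda_{n+1}$ lies in $\tilde H^{2,1}(\mathcal S_0)$. This group is zero, because $H(\mathcal S_0)$ is spanned by $1$ in stem $0$.

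The image of $\tilde H(\mathcal S)$ is thus an $\mathbb F_p[v]$-subalgebra of $H(\mathcal S)$ that surjects onto $H(\mathcal S)/v$. It is therefore all of $H(\mathcal S)$. ∎

## 8. Proof of Theorem B

Write $R=R_{e,k}$.

**Convergence.** Let $X^\bullet$ be $(T^\bullet)^{hS^1}$ or $(T^\bullet)^{tS^1}$, with totalization $X$. We claim that
$$V\otimes X\simeq\operatorname{Tot}(V\otimes X^\bullet).$$
This is clear for finite $V$.

For local $V$, let $Z$ be a generalized Moore spectrum of type $n+1$, with telescope $v^{-1}Z$. The complex $Z_*X^\bullet$ is a finite extension of shifts of $\pi_*X^\bullet/I$. By Proposition 4.1 and $t$-adic completeness, its cohomology vanishes for $s>n+2$. This vanishing line implies
$$v^{-1}Z\otimes X\simeq\operatorname{Tot}(v^{-1}Z\otimes X^\bullet).$$

For $MU$-modules, $L_{n+1}^f=L_{n+1}$. So the right side is $\operatorname{Tot}(L_{n+1}Z\otimes X^\bullet)$, which is $E(n+1)$-local. The left side therefore equals $L_{n+1}Z\otimes X$. This proves the claim with $L_{n+1}Z$ in place of $V$. It follows for $V$, which lies in the thick subcategory generated by $L_{n+1}Z$ [HS, Theorem 8.5].

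The filtrations $\operatorname{Tot}\tau_{\ge2w}(V\otimes X^\bullet)$ now give a spectral sequence from $H(\mathcal S)$, or from $v^{-1}H(\mathcal S)$, to $V_*TC(R)$. It is concentrated in $0\le s\le n+2$, so it converges strongly. It is multiplicative when $V$ is a ring.

**Degeneration.** Put $V^\star=\operatorname{Tot}\tau_{\ge2\star}(V\otimes MU^{\otimes\bullet+1})$. Its associated graded is $\mathrm{gr}\,\mathbb S/I$ or $v^{-1}\mathrm{gr}\,\mathbb S/I$. By sparseness, this is a $\mathrm{gr}\,\mathbb S$-module summand of $V^\star/\tau^{p-1}$.

Hence the thickening of $TC(R)$, with $v$ inverted in the local case, maps to $(V\otimes TC(R))/\tau^{p-1}$. The map is compatible with the projections to the associated graded. By Proposition 7.2, all differentials that raise $w$ by less than $p-1$ vanish. The others raise $s$ by at least $2p-1>n+2$, so they vanish too. This proves the first assertion of Theorem B.

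**The Bott relation.** Let $V$ be a ring. We construct $b$ for $e=p-1$ and $k=\mathbb F_p$, and take its image in the other cases. Here $\varphi$ preserves weights, so $V_*TC(R)$ is a weight-graded ring.

Choose a class $b_0$ of weight $g$ detected by the class of Theorem A. The error $b_0^{p-1}-(-1)^nv_{n+1}$ has weight $0$, stem $|v|$ and positive filtration $s=2h$.

Consider a generator of type (I) or (II) with $s=2h$ and $w=p^{n+1}+h-1$. If $h\ge2$, reduction modulo $p$ forces the factor $t^{-(h-1)}$. Then $S=\{n+1\}$, contradicting $s\ge4$. If $h=1$, there are exactly two such generators:
$$\partial\lambda_{n+1}\qquad\text{and}\qquad\partial\lambda_nt^{-(p-1)p^n}.$$
Multiples of generators by nonzero powers of $v$ contribute nothing further. This is because the generators lie in stems strictly between $-|v|$ and $2|v|$, and only $1$ has stem $0$.

In weight $g$, the classes $\partial\lambda_0x_g$ and $\lambda_0\lambda_nu^g$ have $s=2$ and the same stem as $b$. Multiplication by $b^{p-2}$ is injective on $H(\mathcal S)$, so it maps their span onto the two-dimensional space above.

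The error is therefore $b_0^{p-2}\zeta$ for some $\zeta$ of filtration at least $2$. Put $b=b_0+\zeta$. The terms of $b^{p-1}$ divisible by $\zeta^2$ have filtration at least $4$, so they vanish. Hence
$$b^{p-1}=b_0^{p-1}-b_0^{p-2}\zeta=(-1)^nv_{n+1}.$$

By Theorem A and the finite filtration, $V_*TC(R)$ is free of rank $\rho$ over $\mathbb F_p[b]$, or over $\mathbb F_p[b^{\pm1}]$ in the local case.

**Passage to K-theory.** For finite $k$, the results of [DGM] and [HM] give a cofibre sequence
$$K(R)\to TC(R)\to\Sigma^{-1}H\mathbb Z_p,$$
whose second map factors through $TC(k)$.

Suppose that $V$ is local. Then $V$ kills the third term. The purity theorem [LMMT], [CMNN] states that
$$L_{T(n+1)}K(R)\simeq L_{T(n+1)}K(L_{T(n)\oplus T(n+1)}R).$$
Here $L_{T(n)\oplus T(n+1)}R=L_{K(n)}R$, since $R$ is a $T(n+1)$-acyclic $MU$-module. This proves part 2.

Suppose that $V$ is finite. Then
$$V_*H\mathbb Z_p=\Lambda(\epsilon_1,\dots,\epsilon_n),\qquad V_*TC(k)=\Lambda(\partial,\epsilon_1,\dots,\epsilon_n).$$
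These groups vanish in degrees $\ge|b|$. So $b$ and its relation lift uniquely to $V_*K(R)$.

We claim that $V_*TC(R)\to V_*TC(k)$ is zero in positive degrees. It kills the nonzero weights. In weight zero, the ring generators of positive degree lie in degree $|v|$ or in degrees $2ap^l-1$ with $0<a<p$. The only monomials of $V_*TC(k)$ in these degrees are the $\epsilon_l$.

Each $\epsilon_l$ maps nontrivially to $V_*Hk$. But $TC(R)\to Hk$ factors through $T^0$, whose $V$-homology is even. This proves the claim.

Thus $V_*TC(R)\to V_*\Sigma^{-1}H\mathbb Z_p$ has image exactly the copy of $\mathbb F_p$ in degree $-1$. Its kernel $L$ has finite index in a free $\mathbb F_p[b]$-module of rank $\rho$, so it is also free of rank $\rho$. The long exact sequence now gives part 1. ∎

**Remark 8.1 (the case of $ku_p$).** For $n=1$ and odd $p$, one may take $B=\ell_p$. Let $L_p=KU_p^{h\mathbb F_p^\times}$. The obstruction to an $\mathbb E_\infty$-map $MU[y^{\pm1}]\to L_p$ is a map
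$$ku\times_{H\mathbb Z}H\bigl((p-1)\mathbb Z\bigr)\to\Sigma\, gl_1L_p ,$$
where the source is not completed. Its prime-to-$p$ part lies in $H^1(-;\mathbb F_p^\times)=0$. Its $p$-primary part is detected in $gl_1KU_p$, since $|\mathbb F_p^\times|$ is prime to $p$. It vanishes there because $KU_p$ has an $\mathbb E_\infty$ periodic complex orientation [Bal].

After normalizing $y$, the ring $R_{p-1,\mathbb F_p}[u^{-1}]$ has the coefficients and formal group of $KU_p$. The Goerss–Hopkins–Miller theorem then gives $R_{p-1,\mathbb F_p}\simeq ku_p$.
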